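\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\x}{\times}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Smooth structures with prescribed homology]{Smooth structures on homology four-spheres\\ and on four-manifolds with prescribed homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
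We construct an integral homology four-sphere with infinitely many irreducible smooth structures, no two of which become diffeomorphic after connected sums with homotopy four-spheres. We then find infinite families of smooth structures, distinct in the same strong sense, for every first homology group and every intersection form permitted by the theorems of Donaldson and Rokhlin and by the $11/8$--conjecture. The structures are distinguished by real Seiberg-Witten invariants of finite covers.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A central expectation in four-dimensional topology is that a closed four-manifold with one smooth structure has infinitely many. The classical gauge theoretic invariants can test this only when $b_2^+$ is positive and has the right parity. By passing to double covers, Baykur, Stipsicz and Szab\'o \cite{BSS} confirmed the expectation for almost all four-manifolds with odd intersection form and fundamental group $\Z_{4m+2}$, and they asked about the other finite cyclic groups. Our goal is to show that the phenomenon needs no help from homology. We begin with the extreme case, in which there is no second homology and no connected double cover.

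Call two closed smooth four-manifolds $X$ and $X'$ \emph{essentially distinct} if $X\# S$ and $X'\# S'$ are non-diffeomorphic for all homotopy four-spheres $S$ and $S'$. As usual, $X$ is \emph{irreducible} if each connected sum decomposition of $X$ has a homotopy four-sphere as one of its two summands.

\begin{thm}\label{thma}
There is a closed topological four-manifold with the integral homology of $S^4$ that admits infinitely many pairwise essentially distinct, irreducible smooth structures.
\end{thm}

The closest earlier examples are the exotic definite manifolds with $\pi_1=\Z_2$ of Levine, Lidman and Piccirillo \cite{LLP}, brought down to $b_2=1$ by Stipsicz and Szab\'o \cite{SS}; see \cite{BSS,HNP,LT,CT} for other fundamental groups. With $b_2=0$, Lidman and Piccirillo \cite{LP} distinguished two rational homology spheres with $H_1=\Z_2$, without showing them to be homeomorphic. In December 2026 exotic four-spheres were announced by OpenAI \cite{OAI}. We know these announcements through the accounts \cite{Ver,AP}, which draw consequences from them, including infinite families of smooth structures. If they are correct, then $S^4$ itself is a homology sphere with exotic structures. Our arguments are independent of them, and the families in Theorem~\ref{thma} cannot be produced by summing a fixed manifold with exotic spheres. As far as we know, these are the first essentially distinct smooth structures on an integral homology four-sphere.

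\smallskip
Our second theorem extends this to other homology types. A map $X\to M$ is \emph{acyclic} if it induces isomorphisms on homology with coefficients in every $\Z[\pi_1M]$--module. Such a map identifies the integral cohomology rings, and exhibits $M$ as a plus construction of $X$.

\begin{thm}\label{thmb}
Let $M$ be a closed, oriented four-manifold which, for one of its orientations, is obtained by surgeries along loops from a (possibly empty) connected sum of copies of $S^1\x S^3$, $\CPb$ and $K3$. Then there is an acyclic map $X\to M$ from a closed, oriented topological four-manifold $X$ that admits infinitely many pairwise essentially distinct smooth structures.
\end{thm}

Every finitely presented group is the fundamental group of such an $M$. By \cite{Don87,FQ,HK}, every closed, oriented, smooth four-manifold with finite cyclic fundamental group and odd intersection form is homeomorphic to one of them. So, up to an acyclic map, the main theorem of \cite{BSS} holds for cyclic groups of every order and without exceptions. More generally:

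\begin{corollary}\label{cor:forms}
Let $A$ be a finitely generated abelian group. Let $Q$ be a unimodular form which is either diagonal, or even with $\sigma(Q)\equiv 0 \pmod{16}$ and $\operatorname{rank}Q\geq \frac{11}{8}|\sigma(Q)|$. Then some closed, oriented four-manifold with first homology $A$ and intersection form $Q$ admits infinitely many pairwise essentially distinct smooth structures.
\end{corollary}

For $A=0$ these are all the forms that can occur, unless the $11/8$--conjecture fails. They include the definite forms, the forms $a\langle1\rangle\oplus b\langle-1\rangle$ with $a$ and $b$ even, and the forms of $\#_p K3$ for all $p$. By comparison, Bauer's non-vanishing theorem for connected sums \cite{Bau} stops at four summands.

Our invariant is a variant of Miyazawa's degree \cite{Miy} in the real Seiberg-Witten theory of Tian--Wang \cite{TW} and Nakamura \cite{Nak1,Nak2}, as extended by Baraglia \cite{Bar}. It is multiplicative under gluing along $S^1\x S^2$ and $T^3$, provided the relevant double cover is non-trivial there. The proofs rest on two constructions. The first is a circle sum which preserves the homeomorphism type and multiplies the degree of a finite cover by an odd number greater than one. The second is a homology $T^2\x D^2$ which can be used to kill any curve on a three-torus in homology, while keeping the degree of some finite cover non-zero.

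All our examples have infinite fundamental group, so they do not settle the question of \cite{BSS} as it was posed. They suggest the following.

\begin{question}
Is every closed, oriented, smooth four-manifold the target of an acyclic map as in Theorem~\ref{thmb}? Can the homology sphere in Theorem~\ref{thma} have finite fundamental group?
\end{question}

\noindent\textit{Outline of the paper}: The invariant and its gluing properties are set up in \S\ref{sec:background}. The circle sum is studied in \S\ref{sec:mappingtorus}. In \S\ref{sec:aspherical} we build an aspherical homology sphere with a finite cover of non-zero degree. Theorem~\ref{thma} is proved in \S\ref{sec:proofA}, and Theorem~\ref{thmb} and Corollary~\ref{cor:forms} in \S\ref{sec:prescribed}.

\section{Background results}\label{sec:background}

Unless stated otherwise, manifolds are smooth, compact, connected and oriented.

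\subsection{The real Seiberg-Witten degree}\label{sec:degree} \

We refer to \cite{Nak1,Nak2,Bar} for the foundations. Let $X$ be a four-manifold and let $0\neq \ell\in H^1(X;\Z_2)$. The class $\ell$ defines a double cover $\wt X$ with deck transformation $\iota$, and local systems $\Z_\ell$ and $\R_\ell$. A loop is \emph{odd} if $\ell$ is non-zero on it. We write $b^1_\ell=\dim H^1(X;\R_\ell)$, and $b^+_\ell$ and $\sigma_\ell$ for the positive index and the signature of the intersection form with coefficients in $\R_\ell$. We say that $X$ is \emph{$\ell$--acyclic} if $H^*(X;\R_\ell)=0$.

A \emph{real spin$^c$ structure} $\s$ on $(X,\ell)$ is a spin$^c$ structure on $\wt X$ together with an antilinear isometric lift $I$ of $\iota$ to the spinor bundles, which is compatible with Clifford multiplication and satisfies $I^2=1$. Equivalently, it is a structure on $X$ with group $Spin(4)\x_{\pm1}Pin^-(2)$, where $Pin^-(2)=S^1\cup jS^1$, whose associated double cover is $\wt X$. When they exist, these structures form a torsor over $H^2(X;\Z_\ell)$. A spin structure on $X$ and a homomorphism
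\[ \rho\colon \pi_1(X)\to \Z_4=\langle j\rangle\subset Pin^-(2) \]
lifting $\ell$ determine a real spin$^c$ structure $\s_\rho$ with torsion first Chern class. Conjugation by $i$ shows that $\s_{-\rho}\cong\s_\rho$.

Suppose that $X$ is closed. Choose a metric on $X$ and a form $\eta\in\Omega^+(X;i\R_\ell)$, and consider the $I$--invariant, or \emph{real}, solutions on $\wt X$ of
\begin{equation}\label{eq:sw}
D_A\phi=0,\qquad F_A^+=q(\phi)+\eta .
\end{equation}
The gauge group consists of the maps $u\colon\wt X\to S^1$ with $u\circ\iota=\bar u$. Its identity component is $\exp\Omega^0(X;i\R_\ell)$, and its group of components is
\[ \Gamma(X)=H^1(X;\Z_\ell)\cong \Z_2\oplus\Z^{b^1_\ell}, \]
the element of order two being represented by $u=-1$. Since $H^0(X;\R_\ell)=0$, the identity component acts freely on all real configurations, including the reducible ones. The quotient $\B(X)$ is an affine Hilbert space, namely the Coulomb slice. The solutions of \eqref{eq:sw} form the zero set $\M(X)\subset\B(X)$ of a $\Gamma(X)$--equivariant Fredholm map of index
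\begin{equation}\label{eq:index}
k=\frac{c_1(\s)^2-\sigma(\wt X)}{8}-b^+_\ell+b^1_\ell ,
\end{equation}
and $\M(X)/\Gamma(X)$ is compact.

The determinant line of this map is orientable over $\B(X)$. The subgroup $2\Gamma(X)\cong\Z^{b^1_\ell}$ acts freely, and it preserves the orientation because it consists of squares. So $\M(X)/2\Gamma(X)$ is the compact zero set of an oriented Fredholm section. Its localized Euler class \cite{Bru} is an element
\begin{equation}\label{eq:class}
[\M(X)/2\Gamma(X)]\in H_k(\B(X)/2\Gamma(X);\Z)=\Lambda^k(2\Gamma(X)),
\end{equation}
which is the fundamental class when all solutions are regular. By homotopy invariance, it is independent of the metric and of $\eta$, up to sign.

\begin{definition}
If the class \eqref{eq:class} is non-zero, let $\delta(X,\ell,\s)$ be the largest odd integer dividing it. Otherwise put $\delta(X,\ell,\s)=0$. We write $\delta(X)$ when $\ell$ and $\s$ are understood.
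\end{definition}

This is the odd part of the degree of \cite{Miy,Bar}, whenever the latter is defined.

\begin{remark}\label{rk:zeroth}
We may also compute $\delta$ after adding to $D_A$ a fixed complex linear bundle map commuting with $I$. Indeed, in the Weitzenb\"ock estimate for $\Delta|\phi|^2$ the new terms are bounded by $C|\phi|(|\phi|+|\nabla_A\phi|)$, and they are absorbed by the terms $-|\nabla_A\phi|^2$ and $C'|\phi|^2$. So the pointwise bound on $\phi$, and with it compactness, persists along the linear homotopy.
\end{remark}

\subsection{Necks and pieces}\label{sec:pieces} \

A \emph{neck} is a three-manifold $Y$ with a non-zero class $\ell\in H^1(Y;\Z_2)$, where $Y$ is either a flat $T^3$ or the product of a circle and a round $S^2$. A real spin$^c$ structure on $Y$ means one on $\R\x Y$. On $T^3$, the notation $\s_\rho$ always refers to the translation invariant spin structure.

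\begin{lemma}\label{lem:neck}
Let $Y$ be a neck.
\begin{enumerate}[(a)]
\item $Y$ is $\ell$--acyclic, $H^0(Y;\Z_\ell)=0$ and $H^1(Y;\Z_\ell)=\Z_2$.
\item $S^1\x S^2$ has a unique real spin$^c$ structure, and it extends over $S^1\x D^3$. Every real spin$^c$ structure on $T^3$ has the form $\s_\rho$.
\item Modulo the identity component of the gauge group, the three-dimensional Seiberg-Witten equations have exactly one real solution $\theta_Y$. It is reducible and non-degenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y=S^1\x F$ with $\ell$ pulled back from $S^1$. The K\"unneth formula gives $H^i(Y;\Z_\ell)=H^{i-1}(F;\Z_2)$. This proves (a) and the uniqueness in (b), and the structure on $S^1\x S^2$ is the restriction of some $\s_\rho$ on $S^1\x D^3$. As $H^2(T^3;\Z_\ell)$ is killed by $2$, each of its elements is the Bockstein of a class $\chi\in H^1(T^3;\Z_2)$. Acting by it changes $\s_\rho$ to $\s_{\rho+2\chi}$, which finishes (b).

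The scalar curvature is non-negative, so a solution has $\phi=0$ and a flat connection. By (a), real flat connections exist and form one orbit of the identity component, and the part of the Hessian acting on forms is invertible. On $S^1\x S^2$ the Dirac operator is invertible by the Lichnerowicz formula. On $T^3$ its kernel upstairs consists of parallel spinors. If non-zero, this kernel is the two-dimensional Clifford module over the parallel vector fields. Since $\iota$ is a translation, $I$ would be an antilinear endomorphism of this module with square $1$. This is impossible, because the module is irreducible and quaternionic.
\end{proof}

A \emph{piece} is a triple $(X,\ell,\s)$ such that every component of $\partial X$ is a neck. Attach cylindrical ends to $X$, take $\eta$ with compact support, and use configurations converging to $\theta_Y$ on the ends. By Lemma~\ref{lem:neck}(c), the linearized equations are Fredholm on unweighted Sobolev spaces, and finite energy solutions converge exponentially. Gauge transformations tend to $\pm1$ on each end, and their components again form the group $\Gamma(X)=H^1(X;\Z_\ell)$. The Chern-Simons-Dirac functional of a neck is gauge invariant and has one critical value. So all finite energy trajectories on $\R\x Y$ are constant, and $\M(X)/\Gamma(X)$ is compact.

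The Dirac and signature operators of a neck and of its double cover have symmetric spectra. Hence, by \cite{APS}, formula \eqref{eq:index} still holds, and $\sigma(\wt X)=2\sigma(X)$. As $\sigma(\wt X)=\sigma(X)+\sigma_\ell$, we get $\sigma(\wt X)=2\sigma_\ell$.

Call a piece \emph{tame} if one of the following holds:
\begin{enumerate}[(T1)]
\item $b^+_\ell>0$;
\item $b^+_\ell=b^1_\ell=k=0$;
\item $b^+_\ell=0$, $c_1(\s)$ is torsion, and $X$ has a metric of positive scalar curvature with cylindrical ends.
\end{enumerate}
An $\ell$--acyclic piece satisfies (T2), since $c_1(\s)$ is anti-invariant and $\sigma_\ell=0$. A metric and a perturbation are \emph{regular data} if the linearization is onto at every point of $\M(X)$. Given regular data, we define $\delta(X)$ from the fundamental class \eqref{eq:class}. We will not need its independence of the data.

\begin{lemma}\label{lem:tame}
A tame piece has regular data, and in cases (T1) and (T2) the metrics on the boundary necks may be prescribed. In case (T2) we have $\delta\neq0$. In case (T3), the given metric and $\eta=0$ are regular, and $\delta=1$.
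\end{lemma}

\begin{proof}
Since $\iota$ is free, the usual local argument shows that irreducible solutions are regular for generic $\eta$. In case (T1), a generic $\eta$ admits no reducible solutions.

In case (T2) there is exactly one reducible solution, and its Dirac operator has index zero. Suppose $\phi$ and $\psi$ are non-zero elements of its kernel and cokernel. By unique continuation both are non-zero at some point, so there is $a\in\Omega^1(X;i\R_\ell)$, supported near that point, with $\langle a\cdot\phi,\psi\rangle_{L^2}\neq0$. Changing $\eta$ by a small multiple of $d^+a$ then lowers the dimension of the kernel. So the reducible solution is regular for an open dense set of $\eta$. The irreducible solutions are paired off by $-1\in\Gamma(X)$, and hence $\M(X)$ has an odd number of points.

In case (T3), all solutions are reducible and flat, and their Dirac operators are invertible. So $\M(X)\cong H^1(X;i\R_\ell)$ is regular, and the torus $\M(X)/2\Gamma(X)$ generates the top homology of $\B(X)/2\Gamma(X)$.
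\end{proof}

\subsection{A gluing formula}\label{sec:gluing} \

Product formulas of the following kind along $T^3$ appear in \cite{Miy,Bar}. We need to cut along many necks at once and to allow $b^1_\ell>0$.

\begin{proposition}\label{prop:gluing}
Suppose that a closed $(X,\ell,\s)$ is cut along disjoint necks into tame pieces $X_1,\dots,X_r$. For any regular data on the pieces which agree along the necks,
\[ \delta(X)=\delta(X_1)\cdots\delta(X_r). \]
The numbers $b^1_\ell$, $b^+_\ell$ and $k$ are additive.
\end{proposition}

\begin{proof}
Additivity follows from Lemma~\ref{lem:neck}(a), the Mayer-Vietoris sequence and \eqref{eq:index}. Let $X_T$ be $X$ with the necks stretched to length $T$. Fix a real reference configuration equal to $\theta_Y$ along each neck, and use the induced references on the pieces.

The perturbation and the negative part of the scalar curvature are supported in a set independent of $T$. So the maximum principle and the energy identity bound $|\phi|$ and the energy of solutions on $X_T$ uniformly in $T$. As $T\to\infty$, solutions therefore subconverge, modulo gauge, to broken solutions. There are no non-constant trajectories on the cylinders, so a limit is just a solution on each piece, and the convergence to $\theta_Y$ along the necks is uniformly exponential.

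We are thus in the simplest case of gluing theory. The solutions on the pieces are regular, the limit is non-degenerate, and the identity component of the gauge group acts freely on it. There is no gluing parameter and no obstruction. For large $T$, patching followed by the implicit function theorem shows that $\M(X_T)$ is regular and gives a diffeomorphism
\begin{equation}\label{eq:product}
\M(X_1)\x\dots\x\M(X_r)\cong\M(X_T);
\end{equation}
see \cite[Chapter~4]{Don} or \cite[\S19]{KM}. The construction is the usual one on $\wt X_T$, restricted to real sections, where the invertibility it requires on the necks is Lemma~\ref{lem:neck}(c). One value of $T$ suffices because the spaces $\M(X_i)/\Gamma(X_i)$ are compact. Linear gluing identifies the determinant lines over compact subsets of the connected space $\prod\B(X_i)$, so \eqref{eq:product} preserves orientations up to one overall sign.

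Gauge transformations of the pieces patch together exactly when their limits $\pm1$ agree across each neck. This is the exact sequence
\[ 0\to\Gamma(X)\to\bigoplus_i\Gamma(X_i)\to\bigoplus_Y H^1(Y;\Z_\ell)=\bigoplus_Y\Z_2 , \]
and \eqref{eq:product} is $\Gamma(X)$--equivariant. So $2\Gamma(X)$ has index $2^e$ in $\bigoplus 2\Gamma(X_i)$ for some $e$, and $\M(X_T)/2\Gamma(X)$ is a $2^e$--fold cover of $\prod\M(X_i)/2\Gamma(X_i)$. The inclusion of groups therefore sends the class \eqref{eq:class} of $X$ to $\pm2^e$ times the product of the classes of the $X_i$. This inclusion induces an isomorphism on exterior algebras after inverting $2$. Divisibility is multiplicative under tensor products, and the formula follows.
\end{proof}

The neighborhood $S^1\x D^3$ of an odd loop satisfies (T3). Thus, removing such neighborhoods from a closed manifold does not change $b^1_\ell$, $b^+_\ell$ or $k$, and it does not change $\delta$ as long as the exterior is tame.

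\subsection{Circle sums and finite covers}\label{sec:covers} \

A \emph{circle sum} is formed by removing tubular neighborhoods of two loops, and gluing the boundaries by an orientation-reversing isomorphism of $S^2$--bundles over $S^1$.

\begin{definition}
Let $X$ be a closed four-manifold with finitely many disjoint marked loops. A \emph{good cover} of $X$ is a connected finite cover $X'$, with a class $\ell$ and a real spin$^c$ structure, such that $\delta(X')\neq0$, every component of the preimage of a marked loop is odd and covers it with degree one, and the exterior of this preimage is tame.
\end{definition}

The last condition is automatic if $X'$ satisfies (T1) or (T2). In that case the cover remains good if we also mark parallel copies of the loops.

\begin{lemma}\label{lem:circlesum}
Let the connected manifold $X$ be formed from $X_1,\dots,X_r$ by circle sums which pair off their marked loops. If $X_i$ has a good cover $X_i'$ of degree $d_i$, then $X$ has a connected cover $(X',\ell,\s)$ of degree at most $d_1\cdots d_r$ with
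\[ \delta(X')=\prod_i\delta(X'_i)^{a_i}\quad\text{and}\quad b^+_\ell(X')=\sum_i a_i\,b^+_\ell(X'_i) \]
for some integers $a_i\geq1$.
\end{lemma}

\begin{proof}
Put $d=d_1\cdots d_r$ and take $d/d_i$ copies of $X_i'$. Each marked loop now has $d$ lifts. Match the lifts of paired loops in any way, perform the circle sums, and let $X'$ be a component of the resulting $d$--fold cover of $X$. The double covers and the real spin$^c$ structures can be glued by Lemma~\ref{lem:neck}(b). Now apply Proposition~\ref{prop:gluing}.
\end{proof}

\begin{lemma}\label{lem:homotopysphere}
If $(X,\ell,\s)$ is closed with $b^+_\ell>0$, and $S$ is a homotopy four-sphere, then $\delta(X\# S)=\delta(X)$.
\end{lemma}

\begin{proof}
The manifold $X\# S$ is a circle sum of $X$ and $(S^1\x S^3)\# S$ along odd loops. By Proposition~\ref{prop:gluing}, it suffices to show that $\delta((S^1\x S^3)\# S)=1$.

Let $S^\circ$ be $S$ minus a ball. Take a metric with positive scalar curvature outside $S^\circ$ and with a cylinder $[0,T]\x S^3$ next to $S^\circ$, and take $\eta$ supported in $S^\circ$. Over $S^\circ$ the double cover is trivial, so there we have the ordinary Seiberg-Witten equations. On $S^\circ$ with a cylindrical end, their irreducible moduli space has expected dimension $-1$. For generic $\eta$ it is empty, and the Dirac operator of the reducible solution is invertible.

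Suppose that for a sequence $T\to\infty$ there are solutions $(A_T,\phi_T)$ and non-zero real spinors $\psi_T$ with $D_{A_T}\psi_T=0$, where we take $\psi_T=\phi_T$ if $\phi_T\neq0$. By the Weitzenb\"ock formula, $|\psi_T|$ attains its maximum over $S^\circ$. Rescale $\psi_T$ so that this maximum is $1$. In the limit we get a finite energy solution on $S^\circ$ with its end, which must be the reducible one, and a non-zero bounded harmonic spinor for it. This spinor decays exponentially along the end, a contradiction. So for large $T$ the only solution is the reducible one, and its Dirac operator is injective of index zero. Hence $\delta=1$.
\end{proof}

The next statement plays the role of the finite cover criterion in \cite{BSS}.

\begin{proposition}\label{prop:distinguish}
Let $X_1,X_2,\dots$ be closed four-manifolds. Suppose that they have connected covers $(X_n',\ell_n,\s_n)$ of bounded degree, with $b^+_{\ell_n}>0$ and $\delta(X'_n)\to\infty$. Then infinitely many of the $X_n$ are pairwise essentially distinct.
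\end{proposition}

\begin{proof}
Let $d$ bound the degrees. For a closed $X$, let $\delta_{\max}(X)$ be the supremum of $\delta(X',\ell,\s)$ over all connected covers $X'$ of degree at most $d$ with either orientation, all $\ell$ with $b^+_\ell>0$, and all $\s$. There are finitely many pairs $(X',\ell)$. If $\delta\neq0$, then $k\geq0$ and \eqref{eq:sw} has a solution for a fixed metric and $\eta=0$. The usual estimates then bound $F_A^+$ and $F_A^-$ in $L^2$, which leaves finitely many $\s$. So $\delta_{\max}$ is a finite diffeomorphism invariant. The covers of $X\# S$ are connected sums of covers of $X$ with copies of $S$, so $\delta_{\max}(X\# S)=\delta_{\max}(X)$ by Lemma~\ref{lem:homotopysphere}. Finally, $\delta_{\max}(X_n)\to\infty$.
\end{proof}

\section{Circle sums with a mapping torus}\label{sec:mappingtorus}

Let $P$ be the Poincar\'e homology sphere. Put $W_0=S^1\x P$, with the marked loop $g=S^1\x\{\mathrm{pt}\}$. This section proves:

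\begin{proposition}\label{prop:W}
For each $n\geq1$ there is a smooth manifold $W_n$, obtained by modifying $W_0$ away from a neighborhood $\nu g$, such that
\begin{enumerate}[(a)]
\item there is a homeomorphism $W_n\to W_0$ which is the identity on $\nu g$, and
\item $(W_n,g)$ has an $\ell$--acyclic good cover of degree $30$ with $\delta\geq3^n$.
\end{enumerate}
\end{proposition}

\subsection{The mapping torus and its fundamental group} \

Let $\Delta^*$ be the group generated by the reflections $r_1,r_2,r_3$ in the sides of a hyperbolic triangle, where $x=r_1r_2$, $y=r_2r_3$ and $xy$ have orders $2$, $3$ and $7$. Let $\Delta=\langle x,y\rangle$ be its orientation-preserving subgroup. The quotient $B=\Delta\backslash T^1\mathbb H^2$ of the unit tangent bundle is the Brieskorn homology sphere $\Sigma(2,3,7)$ \cite{Mil}. The group $\Delta^*/\Delta$ acts on $B$ by an orientation-preserving isometric involution $c$, which has fixed points and reverses the Seifert fibers. Define
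\[ E=(\R\x B)\,/\,(t,z)\sim(t+1,c(z)). \]
This is a homology $S^1\x S^3$. It is the surgery on the $2$--twist spin of the pretzel knot $P(-2,3,7)$, the knot behind Miyazawa's exotic projective planes \cite{Miy}. We will take circle sums along a generator of $H_1(E)$ which is not the meridian of this $2$--knot; compare \cite{Plo} for the idea of varying this generator.

The manifold $E$ is the quotient of $\R\x T^1\mathbb H^2$ by the group of pairs $(i,w)\in\Z\x\Delta^*$ such that $i$ is even exactly when $w\in\Delta$. So $\pi_1(E)$ is an extension of this group by $\Z$, and it maps onto $\Delta^*$ with solvable kernel. Let $\gamma\subset E$ be an embedded loop whose class maps to $(1,r_1r_3r_2)$.

\begin{lemma}\label{lem:pi1}
The quotient of $\pi_1(E)$ by the normal closure of $\gamma^4$ is $\Z_4$, generated by $\gamma$.
\end{lemma}

\begin{proof}
We have $(r_1r_3r_2)^2=x\cdot yxy^{-1}$. So modulo $\gamma^4$ the involutions $x$ and $yxy^{-1}$ commute. Conjugating by $y$, we see that $x$, $yxy^{-1}$ and $y^2xy^{-2}$ commute pairwise, and hence the image of $\Delta$ is metabelian. It follows that the quotient of $\pi_1(E)$ is solvable. The perfect group $\pi_1(B)$ therefore maps trivially to it. Since $\pi_1(E)=\pi_1(B)\rtimes\langle\gamma\rangle$, the lemma follows.
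\end{proof}

\subsection{The degree of the mapping torus} \

There is one non-zero class $\ell\in H^1(E;\Z_2)$. The Wang sequence shows that $E$ is $\ell$--acyclic and $H^2(E;\Z_\ell)=0$, so there is at most one real spin$^c$ structure. The following computation is the counterpart, for a free involution, of Miyazawa's computation for $P(-2,3,7)$.

\begin{lemma}\label{lem:E}
$\delta(E)\in\{3,5\}$.
\end{lemma}

\begin{proof}
We use the following result of Mrowka, Ozsv\'ath and Yu \cite{MOY}; see also \cite[\S7]{Man}. Give $B$ its Seifert metric, with unit vertical vector field $\zeta$, and use their Dirac operator, which differs from the Riemannian one by a real constant. Then the Seiberg-Witten equations on $B$ have one reducible and two irreducible gauge orbits of solutions, all non-degenerate. In particular the Dirac operator of the reducible solution is invertible. The two irreducible orbits are exchanged by the quaternionic structure $j$. On one of them the spinor lies in the $+i$ eigenbundle of Clifford multiplication by $\zeta$, and on the other in the $-i$ eigenbundle.

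Since $c$ rotates the normal planes of its fixed set by $\pi$, it has a lift $\tilde c$ to the spin structure with $\tilde c^{\,2}=-1$. So $I_B=j\tilde c$ is an antilinear involution commuting with $j$. Together with $t\mapsto t+1$, it defines the real structure on $\wt E=(\R/2\Z)\x B$. As $I_B$ is antilinear and $c_*\zeta=-\zeta$, it preserves both eigenbundles of $\zeta$, and hence both irreducible orbits.

Each of these orbits contains a real configuration. Indeed, if $I_B\xi=u\cdot\xi$ with $\xi$ irreducible, then $I_B^2=1$ gives $u\circ c=u$. Write $u=e^{if}$. Then $f\circ c=f$, as $c$ has a fixed point, and $e^{if/2}\cdot\xi$ is real.

Now compute with the product metric and $\eta=0$, using Remark~\ref{rk:zeroth}. Solutions on $\wt E$ are periodic gradient trajectories of a single-valued functional, so they are gauge equivalent to constant ones. At an irreducible solution the linearization is $\partial_t+L$ with $L$ self-adjoint and invertible, so it is invertible. The real configurations in an irreducible orbit form one free orbit of the real gauge group. Since $\Gamma(E)=\{\pm1\}$, each of the two irreducible orbits contributes two points to $\M(E)$. There is also one reducible point, which is regular because $E$ is $\ell$--acyclic and the Dirac operator on $B$ is invertible.

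The symmetry $j$ generates an action of $\Z_4$ on the Fredholm map defining $\M(E)$. It fixes the reducible point, where the linearization is invertible, so it preserves the orientation of the determinant line. It permutes the four irreducible points transitively, so they have the same sign. The signed count of $\M(E)$ is therefore $\pm1\pm4$.
\end{proof}

\subsection{The manifolds $W_n$} \

The group $\pi_1(P)$ has order $120$ and contains an element $z$ of order four. Choose disjoint loops $\gamma_1,\dots,\gamma_n$ in $W_0\setminus\nu g$, all freely homotopic to $z$. Let $W_n$ be the circle sum of $W_0$ with $n$ copies of $(E,\gamma)$ along these loops.

\begin{proof}[Proof of Proposition~\ref{prop:W}]
Let $W_n^\circ$ be the exterior of $g$. By Lemma~\ref{lem:pi1} and the Seifert-Van Kampen theorem,
\[ \pi_1(W_n^\circ)=\pi_1(W_0^\circ)=\Z\x\pi_1(P), \]
and the fundamental group of each copy of $E\setminus\nu\gamma$ maps onto a conjugate of $\langle z\rangle$.

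(a) By Freedman's theorems \cite{FQ}, $B$ bounds a contractible topological four-manifold, and $c$ extends to a homeomorphism of it. The mapping torus $U$ of the extension is a topological five-manifold with $\partial U=E$. The inclusion $\nu\gamma\to U$ is a homotopy equivalence, and it is simple because $\operatorname{Wh}(\Z)=0$. Attach $n$ copies of $U$ to $W_0^\circ\x[0,1]$ by identifying $\nu\gamma$ with $\nu\gamma_i\x\{1\}$. The result is a cobordism from $W_0^\circ$ to $W_n^\circ$ which is a product along the boundary. The inclusion of $W_0^\circ$ is a simple homotopy equivalence. The inclusion of $W_n^\circ$ is an isomorphism on $\pi_1$, so it is a homotopy equivalence by duality. Since $\Z\x\pi_1(P)$ is a good group, the topological $s$--cobordism theorem \cite[Theorem~7.1A]{FQ} gives (a).

(b) Let $W_n'$ be the $30$--fold cover corresponding to $\langle g\rangle\x\langle z\rangle$. By (a), it is homeomorphic to the product of a circle and a lens space, so it is spin. Define $\rho$ by $\rho(g)=\rho(z)=1\in\Z_4$, let $\ell$ be its reduction, and use $\s_\rho$. Then $W_n'$ is $\ell$--acyclic. Since $g$ is central, all its lifts are odd and have degree one.

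Each of the $n$ copies of $E\setminus\nu\gamma$ has a diffeomorphic lift to $W_n'$ on which $\ell\neq0$. These lifts and their common complement are $\ell$--acyclic pieces. The real spin$^c$ structure on each lift extends over $E$ by Lemma~\ref{lem:neck}(b). By Proposition~\ref{prop:gluing} and Lemma~\ref{lem:tame}, $\delta(W_n')$ is a non-zero multiple of $\delta(E)^n\geq3^n$.
\end{proof}

\section{An aspherical homology four-sphere}\label{sec:aspherical}

We need a homology sphere to which the manifolds $W_n$ can be attached.

\begin{proposition}\label{prop:N}
There is an aspherical integral homology four-sphere $N$, with a homotopically non-trivial marked loop $g$, that has a good cover with $b^+_\ell>0$.
\end{proposition}

Aspherical rational and integral homology four-spheres were first found by Luo \cite{Luo} and by Ratcliffe and Tschantz \cite{RT}, respectively. The point here is the good cover.

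\subsection{A homology $T^2\x D^2$}\label{sec:V} \

Let $B^\circ\subset B$ be the exterior of a regular Seifert fiber, with meridian $\mu$ and null-homologous longitude $\lambda$. The class of a fiber on $\partial B^\circ$ is $h=\lambda\pm42\mu$. Put
\[ V=S^1\x B^\circ,\qquad \Lambda=H_1(\partial V)=\langle s,\mu,\lambda\rangle, \]
where $s$ is the first factor. There is a map $B^\circ\to S^1\x D^2$ which is an isomorphism on homology and a diffeomorphism on the boundary, and which sends $\lambda$ to $\partial D^2$. So a filling of a boundary three-torus by $V$ maps by a homology isomorphism to the filling by $T^2\x D^2$ which kills the image of $\lambda$.

\begin{lemma}\label{lem:V}
Let $\Lambda'\subset\Lambda$ have finite index, and let $\rho\colon\Lambda'\to\Z_4$ take an odd value on $\Lambda'\cap\langle s,h\rangle$. Then $V$ has a connected finite cover $V'$ which is an $\ell$--acyclic piece, and each of whose boundary components is the cover of $\partial V$ given by $\Lambda'$, with the real spin$^c$ structure $\s_\rho$.
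\end{lemma}

\begin{proof}
Choose $q\geq1$ with $q\Lambda\subset\ker\rho$. The orbifold $\Delta\backslash\mathbb H^2$ is covered by a closed surface with degree $d=168q$: take a $q$--fold cyclic cover of the Klein quartic. The pull-back of $B$ is a circle bundle with Euler number $\pm d/42=\pm4q$. The corresponding cover of $V$ is $V_1\cong T^2\x G$, where $T^2$ is spanned by $s$ and $h$, and $G$ is a surface with $d$ boundary circles. Each boundary component of $V_1$ maps diffeomorphically to $\partial V$.

The group $H_1(V_1)$ is generated by $s$, $h$, the lifts $\mu_1,\dots,\mu_d$ of $\mu$, and classes coming from the handles of $G$. The only relation is $\sum\mu_i=\pm4q\,h$. So there is a homomorphism $\psi\colon H_1(V_1)\to\Lambda/q\Lambda$ which restricts to the quotient map on every boundary component. Let $V'\to V_1$ be the cover given by $\psi^{-1}(\Lambda'/q\Lambda)$. Its boundary components are as required, and $\rho'=\rho\circ\psi$ extends $\rho$ from all of them.

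Since $d$ is even, $G$ has a spin structure which is non-bounding on each boundary circle. Hence $V_1$ and $V'$ have spin structures which are translation invariant on the boundary, and we take $\s_{\rho'}$. Finally, $V'$ is a bundle of two-tori with first homology $\Lambda'\cap\langle s,h\rangle$, on which $\ell=\rho'\bmod2$ is non-zero. The fibers are therefore $\ell$--acyclic, and so is $V'$.
\end{proof}

We assemble these covers in the manner familiar from three-manifold topology \cite{Hem}.

\begin{lemma}\label{lem:filling}
Let $X$ be obtained from a manifold $Z$ by gluing a copy of $V$ to each boundary component. Suppose that $Z$ has a connected finite cover $(Z',\ell,\s)$ such that
\begin{enumerate}[(i)]
\item the lattice $\Lambda'\subset\Lambda$ of each component of $\partial Z'$ contains an odd element of $\langle s,h\rangle$, and
\item $Z'$ is a union along necks of pieces with $b^+_\ell>0$ and with $\delta\neq0$ for all regular data.
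\end{enumerate}
Then $X$ has a connected finite cover with $b^+_\ell>0$ and $\delta\neq0$, in which the preimage of $Z$ consists of copies of $(Z',\ell,\s)$.
\end{lemma}

\begin{proof}
On each component $Y$ of $\partial Z'$, the structure $\s$ has the form $\s_\rho$ by Lemma~\ref{lem:neck}(b). Lemma~\ref{lem:V} gives a cover $V'_Y$ whose boundary consists of some number $n_Y$ of copies of $(Y,\s)$. Put $n=\prod n_Y$. Glue $n$ copies of $Z'$ to $n/n_Y$ copies of $V'_Y$ for each $Y$, and take a component. Proposition~\ref{prop:gluing} and Lemma~\ref{lem:tame} give $\delta\neq0$.
\end{proof}

\subsection{Real K\"ahler surfaces}\label{sec:kahler} \

Let $\wt X$ be a closed K\"ahler surface with a free, isometric, antiholomorphic involution $\iota$, and let $X=\wt X/\iota$. The map $I\phi=\overline{\iota^*\phi}$ on $\Lambda^{0,*}$ makes the canonical spin$^c$ structure real. The K\"ahler form $\omega$ is anti-invariant, so $b^+_\ell>0$. The next lemma is an integral form of the non-vanishing results in \cite{Nak2,Nak3}.

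\begin{lemma}\label{lem:kahler}
Suppose that $\wt X$ is a $K3$ surface, or a product of two curves of genus three with a product metric and a product involution. Then $\delta(X)=1$.
\end{lemma}

\begin{proof}
Let $A_0$ be the canonical connection. By \cite{Tau}, for $\eta=F^+_{A_0}-\frac{i}{4}r\omega$ with $r$ large, the equations \eqref{eq:sw} on $\wt X$ have a single gauge orbit of solutions, that of $(A_0,\sqrt r)$, and its deformation complex is acyclic. Both $\eta$ and this solution are real, and the real deformation complex is a direct summand of the ordinary one. So $\M(X)$ is a single free $\Gamma(X)$--orbit of regular points. The number of points of $\M(X)/2\Gamma(X)$ is a power of two. It remains to show that they have the same sign, that is, that $\Gamma(X)$ preserves the orientation of the determinant line.

We may check this at configurations with $\phi=0$, where the gauge group acts non-trivially only on the determinant of the real Dirac operator. The element $-1$ acts by the parity of the index. This index is $\chi(\mathcal O_{\wt X})$, which is $2$ or $4$. That settles the case of $K3$.

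For a product, $\Gamma(X)/\{\pm1\}$ is the anti-invariant part of $H^1(\wt X;\Z)$. So it is generated by real harmonic gauge transformations $u$ pulled back from one factor. Such a $u$ acts by $w_1$ of the index bundle, in $KO(S^1)$, of the loop of real Dirac operators obtained by closing up the segment from $A_0$ to $u\cdot A_0$. This family is the graded tensor product of a loop of real $\bar\partial$--operators on one factor with the constant operator $\bar\partial$ on the other, whose index is $-2$. So the index bundle is divisible by two, and $w_1=0$.
\end{proof}

\subsection{The construction}\label{sec:N} \

Let $F$ be a surface with non-empty boundary, let $C=F\cup\overline F$ be its double, and let $\tau$ be the reflection of $C$. The quotient $D(F)=(C\x C)/(\tau\x\tau)$ is a closed manifold, the double of $F\x F$. The branch locus $\partial F\x\partial F$ is a union of tori with trivial normal bundles. Let $Z(F)$ be its exterior, and let $\ell$ be the class of the double cover of $Z(F)$ contained in $C\x C$. The meridians of the tori are odd.

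Concretely, let $\Pi$ be $F\x F$ with a neighborhood of the corner $\partial F\x\partial F$ removed. What is left of $\partial F\x F$ and $F\x\partial F$ is a disjoint union of \emph{faces} of $\Pi$. Then $Z(F)$ consists of two copies of $\Pi$, glued by the identity along all faces, and $\ell$ counts the crossings of the faces in $F\x\partial F$.

From now on $F$ is a pair of pants and $F'\to F$ is a connected double cover. The double $C'$ of $F'$ has genus three. We obtain a four-fold cover $Z(F')\to Z(F)$ which is compatible with $\ell$. The first homology of each of its boundary components contains the meridian, as well as twice the first homology of the boundary component below it.

\begin{lemma}\label{lem:Z}
$Z(F')$ has $b^+_\ell>0$, and it has a real spin$^c$ structure with $\delta=1$ for all regular data.
\end{lemma}

\begin{proof}
On a collar $S^1\x[-1,1]\subset C'$ of each circle in $\partial F'$, replace $\tau(\theta,t)=(\theta,-t)$ by
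\[ \tau'(\theta,t)=(\theta+f(t),-t), \]
where $f(t)+f(-t)=2\pi$, with $f=0$ near $-1$ and $f=\pi$ near $0$. Then $\tau'$ is a free orientation-reversing involution. With invariant metrics on the two factors, Lemma~\ref{lem:kahler} applies to $X=(C'\x C')/(\tau'\x\tau)$.

The tori $\partial F'\x\partial F'$ descend to tori in $X$ containing odd loops, so their neighborhoods are $\ell$--acyclic pieces. Their exterior is the union of the truncations of $F'\x F'$ and $\overline{F'}\x F'$. Identify the second with the first by $\tau'\x\mathrm{id}$. The gluing is then the identity on the faces in $F'\x\partial F'$, whose crossings are counted by $\ell$, and a half rotation of the circle factor on the faces in $\partial F'\x F'$. This rotation is isotopic to the identity, so the exterior is $(Z(F'),\ell)$. By Proposition~\ref{prop:gluing}, $b^+_\ell(Z(F'))=b^+_\ell(X)>0$, and $\delta(Z(F'))$ divides $\delta(X)=1$.
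\end{proof}

Write $a_1,a_2,a_3$ and $b_1,b_2,b_3$ for the boundary circles of the two factors of $F\x F$. The branch locus consists of the nine tori $L_{ij}=a_i\x b_j$, with meridians $m_{ij}$. Choose a primitive class $v_{ij}$ on each boundary component of $Z(F)$ as follows:
\[ v_{11}=a_1,\quad v_{12}=b_2,\quad v_{21}=b_1,\quad v_{22}=a_2,\qquad v_{ij}=m_{ij}\ \text{ if } i=3 \text{ or } j=3 . \]
Here we use the product push-offs of $a_i$ and $b_j$.

\begin{definition}
Let $N$ be obtained by gluing nine copies of $V$ to $Z(F)$, so that $\lambda\mapsto v_{ij}$, and so that in addition $s\mapsto m_{ij}$ when $i,j\leq2$. Let $g\subset Z(F)$ be the meridian $m_{33}$, pushed into the interior.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{prop:N}]
\emph{Homology.} By \S\ref{sec:V}, $N$ has the homology of the manifold obtained from $D(F)$ by the four torus surgeries along $L_{ij}$, $i,j\leq2$, which kill $v_{ij}$. We have $\chi(D(F))=2\chi(F)^2=2$, and $H_1(D(F))=\Z^4$ has the basis $a_1,a_2,b_1,b_2$. For $i=1,2$, let $\alpha_i\subset F$ be an arc from the $i$th boundary circle to the third. The double of $\alpha_i\x\alpha_j$ is a sphere which meets $L_{ij}$ once and misses the other three surgery tori. So the exterior of these four tori also has first homology $\Z^4$, and the surgeries kill a basis of it. Hence $H_1(N)=0$ and $\chi(N)=2$, and $N$ is a homology sphere.

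\emph{Asphericity.} The manifold $\Pi$ and its faces are aspherical, and the faces are $\pi_1$--injective. So $Z(F)$ is aspherical, being a graph of such spaces with two vertices and six edges. Its boundary components are $\pi_1$--injective. Indeed, $\pi_1(a_i\x b_j)$ injects into $\pi_1(\Pi)$, and $m_{ij}$ projects to a cycle in the graph through two different edges. The Seifert manifold $B^\circ$ is aspherical with incompressible boundary, so the same holds for $V$. It follows that $N$ is aspherical and that $g$ is non-trivial in $\pi_1(N)$.

\emph{The cover.} We apply Lemma~\ref{lem:filling} to $Z'=Z(F')$. Condition (ii) is Lemma~\ref{lem:Z}. For (i), recall that each lattice $\Lambda'$ contains the odd class $m_{ij}$ and the subgroup $2\Lambda$. If $i,j\leq2$, then $s=m_{ij}$ is the required element. Otherwise $h=m_{ij}\pm42\mu$ is. In the resulting cover every lift of $g$ is a meridian in a copy of $Z(F')$, so it is odd and has degree one.
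\end{proof}

\section{Proof of Theorem~\ref{thma}}\label{sec:proofA}

\begin{proof}[Proof of Theorem~\ref{thma}]
Let $\Sigma_n$ be the circle sum of $(N,g)$ and $(W_n,g)$, formed with the same gluing map for all $n\geq0$. The manifold $\Sigma_0$ is obtained from $N$ by replacing $S^1\x D^3$ with $S^1\x(P\setminus D^3)$, so it is an integral homology sphere. By Proposition~\ref{prop:W}(a), every $\Sigma_n$ is homeomorphic to $\Sigma_0$.

Let $d$ be the degree of the good cover in Proposition~\ref{prop:N}. By Proposition~\ref{prop:W}(b) and Lemma~\ref{lem:circlesum}, $\Sigma_n$ has a connected cover of degree at most $30d$ with $b^+_\ell>0$ and $\delta\geq3^n$. By Proposition~\ref{prop:distinguish}, infinitely many of the $\Sigma_n$ are pairwise essentially distinct.

It remains to prove irreducibility. We have
\[ \pi_1(\Sigma_n)=\pi_1(N)*_{\langle g\rangle}\bigl(\langle g\rangle\x\pi_1(P)\bigr), \]
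where $g$ has infinite order because $N$ is aspherical. Suppose this group is a free product $G_1*G_2$. The fundamental group of the closed aspherical manifold $N$ has one end, so it is conjugate into a factor, and we may assume that it lies in $G_1$. The centralizer of the non-trivial element $g\in G_1$ lies in $G_1$ and contains $\pi_1(P)$. So $G_2$ is trivial. Thus in any connected sum decomposition of $\Sigma_n$ one summand is simply connected. It has $b_2=0$, so it is a homotopy sphere.
\end{proof}

\section{Four-manifolds with prescribed homology}\label{sec:prescribed}

To prove Theorem~\ref{thmb}, we replace each $K3$ summand of $M$, and each $D^2\x S^2$ inserted by a surgery, with a manifold that has the same homology and a good cover.

\subsection{Two more building blocks} \

\begin{lemma}\label{lem:K}
There is a closed four-manifold $K$ with a marked loop and a good cover, and a map $K\to K3$ which is an isomorphism on homology and a diffeomorphism over some ball.
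\end{lemma}

\begin{proof}
Let $R$ be the exterior of two regular fibers in the rational elliptic surface $E(1)$. Its fundamental group is generated by a meridian, and loops in the fiber are null-homotopic. Two logarithmic transforms of multiplicity two turn $E(1)$ into the Enriques surface \cite{GS}. Its double cover is a $K3$ surface, and the corresponding class $\ell$ on $R$ is non-zero on the meridians.

The covering involution preserves a hyperk\"ahler metric, and acts on the parallel self-dual forms with eigenvalues $1,-1,-1$. So it is antiholomorphic for one of the compatible complex structures, and Lemma~\ref{lem:kahler} applies. The neighborhoods of the multiple fibers are $\ell$--acyclic. As in Lemma~\ref{lem:Z}, it follows that $R$ is a piece with $b^+_\ell>0$ and with $\delta=1$ for all regular data.

Glue two copies of $R$ along the same boundary component $T^2\x S^1$, by the identity on the fiber and a reflection on the meridian. The result $Z$ is the exterior of two fibers in the fiber sum $E(2)=K3$. The real spin$^c$ structure on this boundary component is some $\s_\rho$, where $\rho$ takes values in $\{0,2\}$ on the fiber. So the gluing map takes $\rho$ to $-\rho$, and the two structures match.

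Fill both boundary components of $Z$ with $V$, sending $\lambda$ to the meridian, and call the result $K$. The map to $K3$ is given by \S\ref{sec:V}. The class $h=\lambda\pm42\mu$ is odd, so Lemma~\ref{lem:filling} applies with $Z'=Z$. The resulting cover is good for a meridian in $Z$.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $N^\circ$ be the exterior of $g$ in $N$. For one of the two framings of $g$, the identification $\partial N^\circ=S^1\x S^2$ extends to a map $N^\circ\to D^2\x S^2$ which is an isomorphism on homology.
\end{lemma}

\begin{proof}
By duality, $N^\circ$ has the homology of $S^2$, generated by $\{\mathrm{pt}\}\x S^2$. Its plus construction is therefore homotopy equivalent to $S^2$. This gives a map $N^\circ\to S^2$ of degree one on $\{\mathrm{pt}\}\x S^2$. The space of degree one self-maps of $S^2$ has fundamental group $\pi_1(SO(3))=\Z_2$. So for one of the framings, the map can be homotoped to be the projection on the boundary. Pair it with any extension $N^\circ\to D^2$ of the other projection.
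\end{proof}

\subsection{Completing the proofs} \

\begin{proof}[Proof of Theorem~\ref{thmb}]
Since $\CPb$ and $K3$ are simply connected, the surgery loops can be isotoped away from these summands. So, for one orientation,
\[ M=M_0\,\#\,p\,K3\,\#\,q\,\CPb, \]
where $M_0$ is the boundary of a five-dimensional handlebody with handles of index at most two. Add a cancelling pair consisting of a $1$--handle and a $2$--handle, and slide each old $2$--handle once over the new one. Now $M_0$ is obtained from a connected sum $H_0$ of copies of $S^1\x S^3$ by surgery along framed loops $c_1,\dots,c_r$, each of which passes once over the new $1$--handle.

Let $H=H_0\,\#\,(p+1)(S^1\x S^3)$. Mark the loops $c_i$ and the circle factors $y_0,\dots,y_p$ of the additional summands. There is a class $\ell$ for which all the marked loops are odd, and since $\pi_1(H)$ is free it lifts to some $\rho$. The double cover of $H$ has $b_2=0$. By the Gromov-Lawson construction \cite{GL}, the exterior of the marked loops has a metric of positive scalar curvature which is a product near the boundary necks. So with $\s_\rho$ this exterior satisfies (T3). By Proposition~\ref{prop:gluing}, $\delta(H)=1$, and $H$ is a good cover of itself.

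Next, consider $J=(S^1\x S^3)\,\#\,q\,\CPb$, with its circle factor marked and odd. Use $\s_\rho$ on the first summand and a spin$^c$ structure with $c_1^2=-1$ on each $\CPb$. Then $b^1_\ell=b^+_\ell=k=0$. So $J$ is a good cover of itself by Lemma~\ref{lem:tame}.

We now form $X_n$ from $H$ by the following circle sums.
\begin{itemize}
\item Along each $c_i$, attach $(N,g)$, using the surgery framing of $c_i$ and the framing in Lemma~\ref{lem:surgery}.
\item Along each of $y_1,\dots,y_p$, attach $K$.
\item Along $y_0$, attach one more copy of $(N,g)$. Along two parallel copies of $g$ in it, attach $W_n$ and $J$.
\end{itemize}
Let $M_0^*$ be obtained from $M_0$ by replacing each of the $r$ copies of $D^2\x S^2$ with $N^\circ$. Then
\[ X_n\cong M_0^*\,\#\,p\,K\,\#\,q\,\CPb\,\#\,\Sigma_n . \]
The manifolds $X_n$ are all homeomorphic. By Lemma~\ref{lem:circlesum}, they have connected covers of bounded degree with $b^+_\ell>0$ and $\delta\geq3^n$. By Proposition~\ref{prop:distinguish}, infinitely many of them are pairwise essentially distinct.

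Finally, the maps of Lemmas~\ref{lem:K} and~\ref{lem:surgery}, together with the collapse $\Sigma_n\to S^4$, define a map $X_n\to M$. It is the identity outside a union of disjoint simply connected regions of $M$, and it is an isomorphism on integral homology over each of them. A local system on $M$ is trivial on these regions, so the map is acyclic by the Mayer-Vietoris sequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:forms}]
After reversing orientation we may assume $\sigma(Q)\leq0$. A diagonal $Q$ is then the form of a connected sum of copies of $\CP\#\CPb$ and $\CPb$. An even $Q$ as in the statement is zero or indefinite, and by the classification of such forms it is the form of a connected sum of copies of $S^2\x S^2$ and $K3$. Summands $S^2\x S^2$ and $\CP\#\CPb$ arise from surgeries on null-homotopic loops. Surgery on a loop winding $n\geq2$ times around $S^1\x S^3$ gives a rational homology sphere with first homology $\Z_n$. Adding such summands and copies of $S^1\x S^3$, we obtain a manifold $M$ as in Theorem~\ref{thmb} with first homology $A$ and intersection form $Q$. An acyclic map preserves both.
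\end{proof}

\begin{remark}
Taking $Q=\langle1\rangle$ gives infinite exotic families of fake projective planes with any finite first homology group, whereas the examples of \cite{BSS} have first homology of even order. Ours, however, are reducible. We claim irreducibility only in Theorem~\ref{thma}.
\end{remark}

\end{document}
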